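\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\m}{\mathfrak m}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\sX}{\mathsf X}

\title{Nonlinear Voter Models and the Dynamical $\Phi^4_3$ Model}
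\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider weak, spin-flip symmetric perturbations of a finite-range voter model in three dimensions. Near their critical point, the rescaled spin field is shown to converge to the dynamical $\Phi^4_3$ model. If the perturbation has no other stable density, its stationary laws converge to the $\Phi^4_3$ measure. The interaction range is fixed, and may be nearest neighbor, and reversibility is not assumed. The critical window is displaced by a logarithmic term whose coefficient we compute. The proof rests on moment bounds obtained from annihilating random walks, and on a coupling that swaps the spin system for a stochastic PDE over short time intervals.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Summary and Background}
Put a spin $\pm1$ at each site of $\Z^d$. In the \emph{voter model}, each site $x$ copies, at rate one, the spin at $x+y$, where $y$ is drawn from a fixed law $\mu$. When the $\mu$-walk is transient there is an extremal equilibrium $\nu_m$ for each mean spin $m\in[-1,1]$ \cite{HL}. On large scales these equilibria are Gaussian. Bramson and Griffeath \cite{BG} found the Gaussian free field in $d=3$, Z\"ahle \cite{Z} treated $d\ge4$, and Presutti and Spohn \cite{PS} described the time evolution by an Ornstein--Uhlenbeck process. For the long-range model on $\Z$ suggested by Hammond and Sheffield \cite{HS}, Drogin \cite{Dr} obtained fractional Gaussian noise and its Gaussian dynamics, using Lindeberg's method and estimates on coalescing walks.

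All of these theorems use that the copying rule is exactly linear. One would like to know which fields appear when it is not, for example when voters occasionally follow a local majority and occasionally act at random. Cox, Durrett and Perkins \cite{CDP} proved a law of large numbers for such perturbations in $d\geq 3$: the density follows a reaction--diffusion equation. If the rule treats $+1$ and $-1$ alike, the reaction term is odd, and there is a critical point where its linear part vanishes. Grinstein, Jayaprakash and He \cite{GJH} predicted that transitions with this symmetry are governed by the $\Phi^4$ theory, even without detailed balance. See \cite{DG,ACDM} for the physics of nonlinear voter models.

In this paper we prove the weak-coupling form of this prediction in dimension three. We show that, in the critical window, the dynamics converges to the dynamical $\Phi^4_3$ model (Theorem \ref{thm:dyn}), and that the steady states converge to the $\Phi^4_3$ measure of Euclidean field theory (Theorem \ref{thm:stat}).

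The closest earlier results concern the Ising--Kac model, which is reversible and has an interaction range tending to infinity. Its Glauber dynamics converges to the $\Phi^4_d$ equation by \cite{BPRS,FR} for $d=1$, by Mourrat and Weber \cite{MW1} for $d=2$, and by Grazieschi, Matetski and Weber \cite{GMW} for $d=3$. The Gibbs measures were treated in $d=2$ in \cite{HI}. The idea of viewing critical dynamics as a perturbed voter model already appears in \cite{BPRS}. Convergence to $\Phi^4_3$ is also known for a large class of SPDEs with additive noise \cite{HX,SX,FG}. For a short-range reaction--diffusion particle system, Dagallier and Landim \cite{DL} showed that the critical total magnetization converges to a cubic stochastic ODE, and Cardoso, Landim and Tsunoda \cite{CLT} found the corresponding stationary law. We know of no published derivation of $\Phi^4_3$, dynamic or static, from a spin system of fixed range.

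With a fixed range, the drift is not a function of a coarse-grained field. Its local average is taken under the voter equilibria, which are strongly correlated and not explicit. The size of the noise depends on the configuration at order one. Moreover, the first \emph{correction} to local equilibrium contributes to the limit, from every scale down to the lattice. Our main tool for dealing with this is a moment bound that keeps the cancellation in the drift, and is valid for times over which each site undergoes a large number of nonlinear updates.

\subsection{Statement of Results}
Let $\mu$ be a symmetric, finitely supported probability measure on $\Z^3\setminus\{0\}$ whose support generates $\Z^3$, with $\sum_x\mu(x)x_ix_j=2D\,1_{i=j}$. Let $\gamma$ be the probability that the $\mu$-walk never returns to its starting point. In the voter model the spin at $x$ flips at rate
\[
c^0_x(\eta)=\tfrac12\sum_y\mu(y)(1-\eta_x\eta_{x+y}).
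\]
For a local function $G$, the mean $\nu_m(G)$ is a polynomial in $m$, and we write $\nu_m(G)=\sum_j[G]_j\,m^j$. The translate of $G$ by $x$ is $G_x$.

\begin{definition}\label{def:model}
Let $f,g$ be local functions that are odd under $\eta\mapsto-\eta$ and invariant under the reflection $x\mapsto-x$ of $\Z^3$, with
\[
[f]_1=0,\qquad [f]_3=-\lambda<0,\qquad [g]_1=1.
\]
Let $\eps=1/N$ and $F=f+\eps\theta_Ng$, where
\begin{equation}\label{eq:theta}
\theta_N=-B\log N+\theta_\infty+o(1),\qquad B=\frac{3\lambda^2\gamma^2}{8\pi^2D^3},\qquad\theta_\infty\in\R.
\end{equation}
The \emph{critical nonlinear voter model} is the spin system $(\eta_t)$ on $(\Z/N\Z)^3$ with flip rates
\[
c_x=c^0_x-\tfrac\eps2\eta_xF_x,
\]
which are assumed nonnegative. Its rescaled field is $\phi^N_t(x)=\sqrt N\,\eta_{N^2t}(\lfloor Nx\rfloor)$, for $x\in\R^3/\Z^3$.
\end{definition}

Thus the drift of $\eta_x$ is $\cA\eta(x)+\eps F_x$, where $\cA$ generates the rate one $\mu$-walk. The reaction term of \cite{CDP} is $\nu_m(f)$.

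We now recall the limit. Write $\|\cdot\|_\alpha$ for the $B^\alpha_{\infty,\infty}$ norm on $\R^3/\Z^3$, and $\cC^\alpha$ for the closure of the smooth functions in this norm. Fix a radial Schwartz function $\varrho$ with $\hat\varrho$ compactly supported and equal to $1$ near $0$. Put $\varrho_N=N^3\varrho(N\,\cdot)$ and $C_\varrho=\frac\gamma D\int\hat\varrho(k)^2|2\pi k|^{-2}dk$. With $\xi$ a space-time white noise, consider
\begin{equation}\label{eq:spde}
\partial_t\psi^N=D\Delta\psi^N-\lambda(\psi^N)^3+(3\lambda C_\varrho N-B\log N+\vartheta_N)\psi^N+\sqrt{2\gamma}\,\varrho_N*\xi .
\end{equation}
The following known facts are all that we take from the theory of singular SPDEs. Suppose $\vartheta_N\to\vartheta$.
\begin{itemize}
\item[(S1)] If $\psi^N_0\to\Phi_0$ in $\cC^{-3/5}$, then $\psi^N$ converges in probability in $C([0,S],\cC^{-3/5})$, for every $S$. The limit $\Phi$ is a Markov process, the \emph{dynamical $\Phi^4_3$ model} with mass parameter $\vartheta$ \cite{Ha14,CC,MW2}.
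\item[(S2)] For all $a>0$ and $p<\infty$, $\ \sup_N\E\sup_{\psi_0^N}\sup_{0<t\le1}(\sqrt t\,\|\psi^N_t\|_{-1/2-a})^p<\infty$ \cite{MW2,MoW}.
\item[(S3)] $\Phi$ has exactly one invariant law, the \emph{$\Phi^4_3$ measure} \cite{HMk,HMy,HSc}.
\end{itemize}

In the next three theorems $\vartheta=\theta_\infty+\vartheta_*$, where $\vartheta_*$ is the constant defined in \eqref{eq:match}. It depends only on $\mu$, $f$ and $\varrho$.

\begin{theorem}\label{thm:stat}
Suppose that $\nu_m(f)<0$ for all $0<m\le1$. If $\eta_0$ has any stationary law of the critical nonlinear voter model, then $\phi^N_0$ converges in distribution in $\cC^{-3/5}$ to the $\Phi^4_3$ measure with mass parameter $\vartheta$.
\end{theorem}

This is deduced from our main result, which needs no assumption on the reaction term away from $m=0$.

\begin{theorem}\label{thm:dyn}
There is $c>0$ with the following property. Suppose that $\phi^N_0$ converges in distribution to $\Phi_0$ in $\cC^{-3/5}$, and that $\P(\|\phi^N_0\|_{-1/2}\le N^c)\to1$. Then for every $S$ the process $\phi^N$ converges in distribution, in the Skorokhod space of $\cC^{-3/5}$-valued paths on $[0,S]$, to the dynamical $\Phi^4_3$ model with mass parameter $\vartheta$ started from $\Phi_0$.
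\end{theorem}

The convergence comes from a coupling that is uniform in time and has a polynomial rate.

\begin{theorem}\label{thm:coup}
There are $c>0$ and $\vartheta_N\to\vartheta$ such that the following holds for large $N$. If $\|\phi^N_0\|_{-1/2}\le N^c$, then $\phi^N$ can be coupled with the solution of \eqref{eq:spde} started from $\phi^N_0$ so that
\[
\P\Big(\sup_{t\le N^c}\|\phi^N_t-\psi^N_t\|_{-3/5}>N^{-c}\Big)\le N^{-c}.
\]
\end{theorem}

\subsection{Discussion of the Scaling Limit}
Here is an example. In addition to voting, let each site adopt the majority of three independently sampled neighbors at rate $1/N$, and take a uniformly random value at rate $a_N/N$. Let $q_3>0$ be the probability that no two of three walks, started from independent samples of $\mu$, ever meet. The majority rule contributes $\frac{q_3}2(m-m^3)$ to the reaction term, and the noise contributes $-a_Nm$. So $\lambda=q_3/2$. For nearest neighbor $\mu$ we have $D=1/6$, and all three theorems apply when
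\[
a_N=\frac{q_3}2+\frac{81\,q_3^2\gamma^2}{4\pi^2}\,\frac{\log N}N-\frac{\theta_\infty}N .
\]
This system is not reversible, while its scaling limit is.

If the nonlinearity is dropped, \eqref{eq:spde} converges to the Gaussian dynamics of \cite{PS}, which is the short-range counterpart of the field in \cite{Dr}. A perturbation of strength $\eps$ first changes these fluctuations at distance $1/\eps$, and our theorems describe that scale. They say nothing about the limit at fixed $\eps$, where the critical Ising model is expected. We also do not treat heavy-tailed $\mu$, for which we expect fractional $\Phi^4$ models.

\subsection{A Brief Proof Sketch}
Let $Q_t$ be the voter semigroup. Averages of $\eta$ over distance $\sqrt t$ have size $t^{-1/4}$. Since $[f]_1=0$, the function $Q_tF$ has the smaller size $t^{-3/4}$, and it is close to a Wick cube (Section \ref{sec:dual}). The perturbation should therefore have relative effect $\eps\sqrt t$ over time $t$, although each site is updated by it about $\eps t$ times.

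Section \ref{sec:mom} proves this for $t\le N^{2-\delta}$. We expand moments in $\eps$, but keep each factor $Q_uF$ intact until something interacts with it. A weight built from matchings and nearest neighbor distances controls every order of the expansion. The remainder is handled by induction on the time scale, an idea familiar from the correlation function method of \cite{DP}. In Section \ref{sec:mass} we deduce that the drift may be replaced by a Wick cube plus a linear term, whose coefficient produces the logarithm in \eqref{eq:theta}. This plays the role of the second order Boltzmann--Gibbs principle of \cite{GJ}.

The same estimates hold for \eqref{eq:spde}. Once the linear terms are matched and the noises are coupled, the difference of the two fields nearly solves a linear equation. This difference has regularity $1$ and is multiplied by a potential of regularity $-1$, at a loss of only a small power of $N$. We can afford that loss over a macroscopic time $N^{-\delta}$, so on such an interval one model can be swapped for the other (Section \ref{sec:swap}). In Section \ref{sec:glue} the intervals are joined by a small shift of the noise, as in the asymptotic coupling method of \cite{Ha02}. Section \ref{sec:stat} shows that the spin system reaches the critical scale from any initial state, which gives Theorem \ref{thm:stat}.

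\subsection{Notation}
We write $\br x=1+|x|$. A quantity is \emph{negligible} if it is $O(N^{-p})$ for all $p$, and an event holds \emph{w.o.p.} if its complement has negligible probability. We write $a\prec b$ if $a\le C_\iota N^\iota b$ for every $\iota>0$, up to a negligible additive error.

We fix $\delta\in(0,1)$ and $K=N^\kappa$, with $\kappa>0$ small in terms of $\delta$. We write $a\la b$ if $a\prec K^Cb$, where $C$ does not depend on $\delta$, on $\kappa$, or on the order of any moment being estimated. A bound $\la$ in every $L^p(\P)$ thus gives the same bound w.o.p. Such bounds are made uniform in space and time by a union bound over a polynomially fine grid.

Sections \ref{sec:dual}--\ref{sec:mass} use microscopic units. There, $1\le T\le N^{2-\delta}$, all times are $O(T)$, and $\theta=\theta_N$ is any number with $|\theta|\le N^{\delta/2}$. In particular $|[F]_1|\le T^{-1/2}$. Over such times a walk distinguishes the torus from $\Z^3$ only with negligible probability. Let $P_t=e^{t\cA}$, with kernel $p_t$. We call $\eta$ \emph{good} if
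\[
\|P_s\eta\|_\infty\lesssim K\br s^{-1/4}\qquad(0\le s\le T).
\]
The implied constant will increase only boundedly many times. Finally, $(\cG_t)$ is the filtration of the process.

\section{Estimates on the Dual Walks}\label{sec:dual}

\subsection{Annihilating Walks}
A kernel in $j$ variables is \emph{spread at scale $\ell$ with size $b$} if it is $\prec b\ell^{-3j}$, and is negligible unless each variable lies within distance $\prec\ell$ of a given center. The size is $1$ unless specified. We use the local limit theorem, the bounds $\|\nabla^jp_t\|_1\lesssim\br t^{-j/2}$, and the fact that $p_t$ is spread at scale $\br t^{1/2}$. Two walks on $\Z^3$ with initial displacement $x$ meet with probability
\[
H(x)=\gamma\int_0^\infty p_s(x)\,ds\sim\frac{\gamma}{4\pi D|x|}.
\]

For $\x=(x_1,\dots,x_n)$ let $\eta_\x=\prod_i\eta_{x_i}$. Run independent walks from these points, and kill two living walkers when they meet. Ties at time $0$ are resolved in the order of the labels. By duality, $Q_t\eta_\x$ is the expected product of $\eta$ over the walkers alive at time $t$. The dead walkers can be arranged in pairs that have met. So the coefficients of the multilinear polynomial $Q_t\eta_\x$ are nonnegative and, up to negligible errors, are dominated by those of
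\begin{equation}\label{eq:dom}
\sum_\pi\prod_{ij\in\pi}H(x_i-x_j)\prod_{k\in\pi^c}P_t\eta(x_k).
\end{equation}
Here $\pi$ runs over partial matchings of $\{1,\dots,n\}$, and $\pi^c$ is the set of unmatched indices. This leads us to set, for $t\geq1$,
\[
M_t(\x)=\max_\pi\ t^{-|\pi^c|/4}\prod_{ij\in\pi}\big(\br{x_i-x_j}\wedge\sqrt t\big)^{-1}.
\]
Suppose a kernel $q$ in $j$ variables is spread at scale $\sqrt t$ with size $b$. Since $\br x^{-2}$ has average $\prec1/t$ at this scale, Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
\sum_\y|q(\y)|M_t(\y)\prec(b\|q\|_1)^{1/2}\,t^{-j/4}.
\end{equation}

\begin{lemma}\label{lem:forest}
Start independent walks from independent points whose laws are spread at scale $\sqrt t$, with $t\ge1$. Given a forest on their labels with $e$ edges, the probability that the two walks of every edge meet is $\prec t^{-e/2}$. On $\Z^3$ this holds with an infinite time horizon.
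\end{lemma}
\begin{proof}
Outside an event of probability $O(e^{-ct})$, the number $j_s$ of jumps of each walk by time $s$ is at most $2(t+s)$ for all $s$. Given one such path, an independent walk meets it with probability
\[
\prec t^{-3/2}+\int(t+s)^{-3/2}(ds+dj_s)\prec t^{-1/2}.
\]
Now remove the leaves of the forest one at a time.
\end{proof}

For $j$ odd, $[\eta_\y]_1$ is the probability that exactly one of the $j$ walkers survives forever on $\Z^3$. Join two labels if their walks meet. The indicator of a single survivor equals the number of matchings in this graph with $|\pi^c|=1$, unless the graph contains such a matching together with a further edge. Those edges form a forest. Hence, for $q$ spread at scale $\sqrt t$,
\begin{equation}\label{eq:wick}
\sum_\y|q(\y)|\Big|[\eta_\y]_1-\sum_{|\pi^c|=1}\prod_{ik\in\pi}H(y_i-y_k)\Big|\prec t^{-(j+1)/4}.
\end{equation}

\begin{lemma}\label{lem:eval}
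Let $\eta$ be good and $t\ge1$. If $q$ is spread at scale $\sqrt t$ in $j$ variables, then $\sum_\y|q(\y)||Q_t\eta_\y|\prec K^jt^{-j/4}$. For any $n$ points $\x$, we have $|Q_t\eta_\x|\prec K^nM_t(\x)$.
\end{lemma}
\begin{proof}
For a set $I$ of labels, let $Y(I)$ be the product of $\eta$ over the survivors when only the walks in $I$ are used. Define $Y^c$ recursively by $Y(I)=\sum\prod_{I'}Y^c(I')$, summing over partitions of $I$ into blocks $I'$. Then $Y^c(I')$ is bounded and depends only on the walks in $I'$. Since $Y$ is multiplicative over groups of walks that do not meet, $Y^c(I')$ vanishes unless the meetings connect $I'$. By independence,
\[
Q_t\eta_\y=\sum\prod_{I'}\E Y^c(I').
\]
A singleton contributes $P_t\eta(y_i)=O(Kt^{-1/4})$. After summing against the bound on $q$, a block of size $k\ge2$ contributes $\prec t^{-(k-1)/2}\le t^{-k/4}$, by Lemma \ref{lem:forest}. This proves the first bound. For the second, use \eqref{eq:dom} for time $t/2$ and the first bound for the remaining time.
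\end{proof}

\subsection{Cancellation in the Drift}
Let $G^{(j)}$ be the symmetric kernel of the degree $j$ part of a multilinear polynomial $G$.

\begin{lemma}\label{lem:odd}
Let $1\le s\le u$, and let $\x$ consist of a bounded odd number of points within distance $\prec\sqrt s$ of $0$. Then $[\eta_\x]_1\lesssim s^{1/4}M_s(\x)$ and
\[
\|(Q_u\eta_\x)^{(1)}-[\eta_\x]_1p_u\|_1\prec s^{3/4}u^{-1/2}M_s(\x).
\]
If $\eta$ is good and $u\ge2s$, then $|Q_u\eta_\x-[\eta_\x]_1P_u\eta(0)|\la(s/u)^{3/4}M_s(\x)$.
\end{lemma}
\begin{proof}
The terms of degree $j$ in \eqref{eq:dom} have total mass $\lesssim s^{j/4}M_s(\x)$, which gives the first claim. Let $\tau$ be the first time at which one walker is left. If $j\geq3$ walkers are alive at time $v\ge s$ and $\tau<\infty$, then $(j-1)/2$ further pairs must meet. Therefore
\[
\P(v<\tau<\infty)\lesssim\sum_{j\ge3}s^{j/4}M_s(\x)v^{-(j-1)/4}\lesssim s^{3/4}v^{-1/2}M_s(\x).
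\]
At time $\tau\le u$ the survivor is at distance $\prec\sqrt{s+\tau}$ from $0$. Its conditional law at time $u$ is then within $\prec\sqrt{(s+\tau)/u}$ of $p_u$ in $\ell^1$. Summing over dyadic ranges of $\tau$ proves the second claim. For the last claim, use the second at time $u/2$ and apply $Q_{u/2}$. By Lemma \ref{lem:eval}, the part of degree $j\ge3$ contributes $\la(s/u)^{j/4}M_s(\x)$.
\end{proof}

We write $F^t_x=Q_tF_x$, and compare it with the Wick polynomial
\[
W^t_x=-\lambda(P_t\eta(x))^3+(3\lambda\sigma_t+\eps\theta)P_t\eta(x),\qquad\sigma_t=H*p_{2t}(0).
\]

\begin{lemma}\label{lem:F}
The polynomial $F^t=F^t_0$ is odd and has bounded degree. Moreover:
\begin{enumerate}
\item[(a)] $(F^t)^{(j)}$ is spread at scale $\br t^{1/2}$, with size $1$ if $j\ge3$ and size $\br t^{-1/2}$ if $j=1$;
\item[(b)] $\|(F^t)^{(j)}-[F]_j\,p_t^{\otimes j}\|_1\prec\br t^{-1/4}$ for every $j$;
\item[(c)] $\|(F^t)^{(1)}-(3\lambda\sigma_t+\eps\theta)p_t\|_1\prec\br t^{-5/8}$.
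\end{enumerate}
\end{lemma}
\begin{proof}
We may take $t$ large. For $j\ge3$, (a) follows from \eqref{eq:dom}. Lemma \ref{lem:odd} with $s=1$ gives $\|(F^{t/2})^{(1)}\|_1\prec t^{-1/2}$. Apply $Q_{t/2}$ and \eqref{eq:dom}. A term of higher degree needs a meeting to become linear, which costs $t^{-1/2}$. This proves (a) for $j=1$.

The walks meet after time $\sqrt t$ with probability $\prec t^{-1/4}$. Up to this error, the number of survivors at time $\sqrt t$ is final, and they continue independently from points at distance $\prec t^{1/4}$ from $0$. This gives (b).

For (c), put $v=t^{2/3}$ and write $F^t=Q_{t-v}F^v$. By Lemma \ref{lem:forest}, histories in which two different pairs meet after time $v$ have mass $\prec1/v$. Up to that error in $\ell^1$, we have $(F^t)^{(1)}=q*p_{t-v}$, where
\[
q(y)=(F^v)^{(1)}(y)+3\sum_{y',y''}(F^v)^{(3)}(y,y',y'')\,\P(\text{walks from }y',y''\text{ meet by time }t-v).
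\]
The kernel $q$ is spread at scale $\sqrt v$ with size $v^{-1/2}$, and it is even by reflection symmetry. A second order Taylor expansion shows that $q*p_{t-v}$ is within $\prec v^{-1/2}\cdot v/t$ of a multiple of $p_t$. So $(F^t)^{(1)}$ is within $\prec t^{-2/3}$ of its total mass times $p_t$. As $\nu_m$ is invariant, this mass is
\[
[F]_1-\sum_{j\ge3}\sum_\y(F^t)^{(j)}(\y)[\eta_\y]_1.
\]
By \eqref{eq:wick}, (b) and Cauchy--Schwarz, it equals $[F]_1-3[F]_3\sigma_t$ up to an error $\prec t^{-5/8}$. Finally $[F]_1=\eps\theta$ and $[F]_3=-\lambda+O(t^{-1/2})$.
\end{proof}

\section{Moment Bounds for the Nonlinear Model}\label{sec:mom}

\subsection{Weights}
Fix $t\ge1$ and write $\bar\ell=\ell\wedge\sqrt t$. Consider a finite family of balls with centers $x_i$ and radii $\ell_i\ge1$, some of which are \emph{marked}. Put $d_{ij}=|x_i-x_j|+\ell_i+\ell_j$ and $k_{ij}=1/\bar d_{ij}$. The \emph{weight} of the family is
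\[
w_t=\Big(\max_\pi\ t^{-|\pi^c|/4}\prod_{ij\in\pi}k_{ij}\Big)\prod_{j\text{ marked}}\max_{i\ne j}k_{ij},
\]
where an empty maximum is $t^{-1/2}$. We call the factor attached to a marked ball its \emph{gain}. For unmarked unit balls, $w_t\asymp M_t$. The weight decreases when radii increase. It changes by a factor $\prec1$ if a ball is moved by a distance $\prec$ its radius.

\begin{lemma}\label{lem:w}
The following hold, with constants depending on the number of balls.
\begin{enumerate}
\item[(a)] If $w_t'$ is the weight after deleting unmarked balls $i,j$, then $k_{ij}w'_t\le w_t$.
\item[(b)] If $w_t'$ is the weight after deleting two of three identical unmarked balls of radius $\ell$, then $w_t\lesssim\bar\ell^{-1}w_t'$.
\item[(c)] Sum $w_t$ over the center of one unit ball, against a kernel spread at scale $\ell$ around $x$. The result is $\prec$ the weight with that ball replaced by the ball of center $x$ and radius $\ell$, keeping its mark.
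\end{enumerate}
\end{lemma}
\begin{proof}
For (a), add $ij$ to a matching, and note that deleting balls can only reduce gains.

In (b) the gains do not change. If the deleted balls $o,o'$ are matched to other balls $i,i'$, then $d_{ii'}\le2\max(d_{io},d_{i'o'})$ gives $k_{io}k_{i'o'}\le2\bar\ell^{-1}k_{ii'}$, and we match $i$ to $i'$. If only $o$ is matched, its edge contributes at most $\bar\ell^{-1}$, and its partner takes over the factor $t^{-1/4}$ of $o'$. If $o,o'$ are matched together or are both unmatched, they contribute at most $\bar\ell^{-1}$.

For (c), call the moving ball $o$. At most one marked $j\neq o$ has its gain more than doubled by the presence of $o$. Indeed, for two such balls $j,j'$ we would have $d_{jo},d_{j'o}<d_{jj'}/2$. So $w_t$ is bounded by a constant times a sum of products, indexed by a matching and a choice of neighbor for each marked ball, in which at most three factors involve $o$. These are its matching edge, its own gain, and one other gain. As $\sum_{|y|\le\ell}\br y^{-3}\prec1$, the average of $k_{io}^3$ is $\prec$ its value for the enlarged ball. H\"older's inequality finishes the proof.
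\end{proof}

A \emph{decorated monomial} is a formal product
\[
\m=\prod_i\eta_{x_i}\prod_jF^{u_j}_{x_j}.
\]
We call its factors \emph{spins} and \emph{drift factors}. To a spin we attach an unmarked unit ball, and to $F^u_x$ a marked ball with center $x$ and radius $\br u^{1/2}$. This defines $w_t(\m)$. The weight of a sum or integral of decorated monomials is the sum or integral of their weights times the absolute values of the coefficients.

To \emph{open} a drift factor is to expand it into spins. By Lemma \ref{lem:F}(a) and Lemma \ref{lem:w}(b),(c), up to a factor $\prec1$,
\begin{equation}\label{eq:open}
\text{opening a drift factor of radius $\ell$ replaces its gain by $\bar\ell^{-1}$ in the weight.}
\end{equation}
Thus a drift factor can be opened at no cost once another ball is near it.

The generator is $L=L_0+\eps L_1$, where $L_0$ is the voter generator, and $L_1$ replaces one spin $\eta_z$ of a multilinear monomial by $F_z$, in all possible ways. Define
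\[
\m^v=Q_v\Big(\prod_i\eta_{x_i}\Big)\prod_jF^{u_j+v}_{x_j}.
\]
Regard this as a product $\prod_kG_k$, in which all the spins together form one factor. Each $G_k$ solves $\partial_vG_k=L_0G_k$. If $\nabla_z$ denotes the increment under a flip at $z$, then
\begin{equation}\label{eq:leibniz}
(L-\partial_v)\m^v=\eps\sum_k(L_1G_k)\prod_{l\ne k}G_l+\sum_zc_z\sum_{|S|\ge2}\prod_{k\in S}\nabla_zG_k\prod_{l\notin S}G_l=:C_v\m+\eps I_v\m .
\end{equation}
Here the \emph{collision} $C_v\m$ is the second sum with $c^0_z$ in place of $c_z$, and the \emph{insertion} $\eps I_v\m$ is everything else. We open the drift factors on which $L_1$ or $\nabla_z$ acts, and no others. So a collision lowers the number of drift factors, and an insertion raises it by at most one. Count each drift factor as $d_0$ spins, with $d_0$ a large constant. Then either operation raises the total count by at most $d_0$.

\begin{lemma}\label{lem:step}
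For $v\lesssim t$, the weights of $\m^v$, $C_v\m$ and $I_v\m$ are respectively
\[
\prec w_t(\m),\qquad\prec\br v^{-1}w_t(\m),\qquad\prec\sqrt t\,\br v^{-1}w_t(\m).
\]
\end{lemma}
\begin{proof}
Fix a matching in \eqref{eq:dom}. Let $w'$ be the weight of the family in which the matched spins are deleted, the other spins have radius $\br v^{1/2}$, and the drift factors have radius $\br{u_j+v}^{1/2}$. By Lemma \ref{lem:w}(a), the coefficient of the matching times $w'$ is $\lesssim w_t(\m)$. It therefore suffices to compare with $w'$. The first bound is now Lemma \ref{lem:w}(c).

When $L_1$ acts on a spin, it marks the ball, which gives a gain $\lesssim\br v^{-1/2}$. When it acts on a drift factor of radius $\ell$, it opens that factor and marks one of the new spins. A gain of at least $t^{-1/2}$ is then replaced by $\bar\ell^{-2}\lesssim\br v^{-1}$. Both terms obey the third bound.

It remains to bound by $\br v^{-1}w'$ the term of a set $S$, with $c_z$ replaced by any bounded even local function. Order the radii of the $s\geq2$ factors in $S$ as $\ell_1\le\dots\le\ell_s$. On a multilinear monomial, $\nabla_z$ multiplies by $-2$ if $\eta_z$ is present, and by $0$ otherwise. So each factor in $S$ has one spin located at $z$.

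In particular, the $k$th ball is within distance $\prec\ell_k$ of the first. By \eqref{eq:open}, opening the factors with $k\ge2$ costs $\prec1$, and opening the first, if it is a drift factor, costs $\prec\ell_2/\ell_1$. The even number of spins supplied by $c_z$ can be deleted by Lemma \ref{lem:w}(b). For each $k\ge2$, pinning a spin at $z$ gives a factor $\prec\ell_k^{-3}$. Replace its unit ball by the $k$th ball. This changes one matching edge by a factor $\prec\ell_k$, and it reduces no gain because a unit ball remains at $z$. Finally, sum over $z$ using the kernel of the first factor, and over all other spins, by Lemma \ref{lem:w}(c). The result is
\[
\prec\frac{\ell_2}{\ell_1}\prod_{k\ge2}\ell_k^{-2}\,w'\le\frac{w'}{\ell_1\ell_2}\le\frac{w'}{\br v}.\qedhere
\]
\end{proof}

Iteration of $Q_t\m=\m^t+\int_0^tQ_{t-v}C_v\m\,dv$ stops after boundedly many steps. Any drift factors that remain have radius at least $\sqrt t$, so they can be opened at no cost. Hence
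\begin{equation}\label{eq:plain}
Q_t\m=\sum_\x q(\x)\eta_\x\qquad\text{with}\qquad\sum_\x|q(\x)|M_t(\x)\prec w_t(\m).
\end{equation}

\subsection{The Moment Bound}
Let $\cM_t=\eta_t-\eta_0-\int_0^t(\cA\eta_s+\eps F(\eta_s))\,ds$. Then
\begin{equation}\label{eq:mild}
\eta_t=P_t\eta_0+X_t+J_t,\qquad X_t=\int_0^tP_{t-s}\,d\cM_s,\qquad J_t=\eps\int_0^tP_{t-s}F(\eta_s)\,ds.
\end{equation}
The flip rates are bounded. So $P_sX_t(x)$ is the final value of a martingale with bracket $O(\br s^{-1/2})$ and jumps $O(\br s^{-3/2})$. By Freedman's inequality, from any initial state, w.o.p.
\begin{equation}\label{eq:X}
\|P_sX_t\|_\infty\prec\br s^{-1/4}\qquad(s,t\le N^2).
\end{equation}

\begin{proposition}\label{prop:mom}
Let $\eta_0$ be good, and let $\m$ have $n$ factors. For $t\lesssim T$, and with $C$ independent of $n$:
\begin{enumerate}
\item[(a)] w.o.p., $\eta_t$ is good and $\|J_t\|_\infty\la\eps\br t^{1/4}$;
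\item[(b)] $|\E\,\m(\eta_t)|\prec K^{Cn}w_{\br t}(\m)$;
\item[(c)] $|\E[\m(\eta_t)-Q_u\m(\eta_{t-u})]|\prec K^{Cn}\eps\sqrt u\,w_u(\m)$ for $1\le u\le t/2$.
\end{enumerate}
\end{proposition}

We first note a consequence of (b). Let $q$ be spread at scale $\ell$. Expanding an even power and applying Lemma \ref{lem:w}(c) to every factor gives
\begin{equation}\label{eq:Lp}
\Big\|\sum_yq(y)F^u_y(\eta_t)\Big\|_{L^p}\la\big(\ell\wedge\br t^{1/2}\big)^{-3/2},\qquad
\Big\|\sum_yq(y)\eta_t(y)\Big\|_{L^p}\la\big(\ell\wedge\br t^{1/2}\big)^{-1/2}.
\end{equation}
Integrating in time, we see that (b) up to a given time implies the bound on $J$ up to that time.

\begin{proof}
Part (b) is clear for $t\le1$. Let $R=N^{\delta'}$, where $\delta'$ is a small constant multiple of $\delta$. We assume (b) up to time $t_0$, for all good initial states, and prove it for $t\le Rt_0$ with $t\lesssim T$. Boundedly many such steps suffice.

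\textbf{Step 1: the state stays good.} Divide $[0,t]$ into at most $R+1$ intervals of length at most $t_0$. If an interval starts in a good state, then w.o.p.\ it adds $\la\eps t_0^{1/4}$ to $\|J\|_\infty$. Since $\eps\sqrt T\le N^{-\delta/2}$, these contributions sum to at most $T^{-1/4}$. By \eqref{eq:mild}, \eqref{eq:X} and induction over the intervals, the state is good throughout $[0,t]$ w.o.p., with a constant that does not depend on the interval.

\textbf{Step 2: the expansion.} Let $k$ be a large integer and $u=t/(2(n+2k+1))$. For $u\le s\le t$, Dynkin's formula gives
\begin{equation}\label{eq:dynkin}
\E\,\m(\eta_s)=\E\,\m^u(\eta_{s-u})+\int_0^u\E\,(C_v\m+\eps I_v\m)(\eta_{s-v})\,dv .
\end{equation}
Start with $s=t$. Apply \eqref{eq:dynkin} again, with the same $u$, to every monomial under the integral, and continue until $k$ insertions have been made. At most $n+2k$ operations occur, so all times stay above $t/2$. By Lemma \ref{lem:step}, the monomials with $j$ insertions have total weight $\prec(\eps\sqrt t)^jw_t(\m)$. They have $O(n+j)$ factors.

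Those with $j<k$ are evaluated through the first term of \eqref{eq:dynkin}, on a good state. Lemmas \ref{lem:eval} and \ref{lem:F}(a) give $|F^{u'}_x|\la t^{-3/4}$ for $u'\ge u$, and Lemma \ref{lem:eval} bounds the spins. So such a monomial contributes $\prec K^{C(n+j)}$ times its weight. Since $K^C\eps\sqrt t\le1$, these terms satisfy (b). The exponent $C$ obtained here does not depend on the induction hypothesis.

A monomial with $k$ insertions is evaluated at a time $s\ge t/2$. Condition on the state at time $s-t/(2R)$ and use the induction hypothesis. Passing from $w_t$ to $w_{\br{t/2R}}$ costs at most $CR$ for each factor. The total is therefore
\[
\prec(KR)^{C'(n+k)}N^{-\delta k/2}\,w_t(\m).
\]
If $\delta'$ and $\kappa$ are small and $k$ is a large multiple of $n$, this is at most $w_t(\m)$. We have proved (a) and (b).

\textbf{Step 3: comparison with the voter model.} For (c), apply Dynkin's formula back to the fixed time $t-u$, and iterate on collisions only. The terms without an insertion sum to $\E\,Q_u\m(\eta_{t-u})$. The others have $w_u$-weight $\prec\eps\sqrt u\,w_u(\m)$ and are evaluated at times at least $u$. Bound them by (b), conditioning on the state $u$ units of time earlier.
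\end{proof}

\section{Asymptotics for the Drift}\label{sec:mass}

\subsection{Replacing the Drift}
Define
\[
Y^r_t(x)=F_x(\eta_t)-F^r_x(\eta_{t-r}),\qquad b(r)=\int_0^r[L_1F^s]_1\,ds .
\]

\begin{lemma}\label{lem:BG}
Let $\eta_0$ be good, $r\ge1$ and $t\ge2r$. Then $|b(r)|\prec1$ and
\begin{align}
\|(F^r_x-W^r_x)(\eta_{t-r})\|_{L^p}&\la r^{-3/4-1/16},\label{eq:BG0}\\
|\E[Y^r_t(x)\mid\cG_{t-2r}]|&\la\eps r^{-1/4}\quad\text{w.o.p.}\label{eq:BG1}
\end{align}
If $u\ge10r$ and $t\ge3u$, then w.o.p.
\begin{equation}\label{eq:BG2}
\big|\E[Y^r_t(x)-\eps b(r)P_r\eta_{t-r}(x)\mid\cG_{t-3u}]\big|\la\eps^2u^{1/4}+\eps r^{1/2}u^{-3/4}.
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{eq:BG0}, expand an even power into spins and use Proposition \ref{prop:mom}(b) over time $r$. Lemma \ref{lem:F} and \eqref{eq:cs} bound the parts of degree $1$, $3$ and at least $5$ by $r^{-3/4-1/16}$, $r^{-3/4-1/8}$ and $r^{-5/4}$. The bound \eqref{eq:BG1} is Proposition \ref{prop:mom}(c), since $w_r(F_x)=r^{-3/4}$.

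For \eqref{eq:BG2} we may take $x=0$ and $t=3u$. With $O_s=L_1F^s$, Dynkin's formula gives
\[
\E Y^r_t(0)=\eps\int_0^r\E\,O_s(\eta_{t-s})\,ds .
\]
By Lemma \ref{lem:step}, $O_s$ has $w_{v}$-weight $\prec\br s^{-1}v^{-1/4}$ for any $v\ge\br s$. Take $v=u$. Proposition \ref{prop:mom}(c) then replaces $\E\,O_s(\eta_{t-s})$ by $\E\,Q_{u-s}O_s(\eta_{t-u})$, with error $\la\eps u^{1/4}\br s^{-1}$.

Next take $v=\br s$. By \eqref{eq:plain}, $Q_{\br s}O_s$ is a combination of odd monomials within distance $\prec\br s^{1/2}$ of $0$, with $M_{\br s}$-weight $\prec\br s^{-5/4}$. Lemma \ref{lem:odd} gives $|[O_s]_1|\prec\br s^{-1}$, so $|b(r)|\prec1$. For good $\eta$ it also gives
\[
|Q_{u-s}O_s(\eta)-[O_s]_1P_u\eta(0)|\la\br s^{-1/2}u^{-3/4}.
\]
Integrate over $s$. Finally, $|P_r\eta_{t-r}-P_u\eta_{t-u}|$ has a martingale part of mean zero and a drift part $\la\eps u^{1/4}$, so the two terms have the same mean up to that error.
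\end{proof}

\subsection{The Logarithmic Shift}
\begin{lemma}\label{lem:b}
There is a constant $b_*$, depending only on $\mu$ and $f$, such that $b(r)=\frac B2\log r+b_*+o(1)$ when $\theta=O(\log N)$ and $r\to\infty$ with $r\le T$.
\end{lemma}
\begin{proof}
As a function of $\theta$, $b(r)$ is a quadratic polynomial, and it is $\prec1$ for $|\theta|\le N^{\delta/2}$. (That bound used only the voter semigroup.) So we may set $\theta=0$ at a cost of $o(1)$. Now $F=f$, and $[L_1F^s]_1$ does not depend on $N$. It is enough to show
\begin{equation}\label{eq:bprime}
[L_1F^s]_1=\frac B{2s}+O(s^{-1-c}).
\end{equation}
We take $N=\lceil s\rceil$ and $T=s$, so that $\prec$ hides a factor $s^{o(1)}$.

By \eqref{eq:plain} and Lemma \ref{lem:odd}, each decorated monomial in $L_1F^s$ satisfies $|[\m]_1|\prec s^{1/4}w_s(\m)$. The linear part of $F^s$ contributes nothing, since $[f]_1=0$. The parts of degree at least five contribute $\prec s^{-3/2}$. What remains is
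\[
3\sum_{y,y',y''}(F^s)^{(3)}(y,y',y'')\,[F_y\eta_{y'}\eta_{y''}]_1 .
\]
If $d$ is the least distance among the three points, the bracket is $\prec\br d^{-2}+s^{-1}$. So triples with $d\le s^{0.49}$ contribute $\prec s^{-1.01}$.

For the other triples apply $Q_u$ with $u=s^{0.97}$, which does not change the bracket. Up to a negligible error, the three factors evolve independently into $F^u_y\,P_u\eta(y')P_u\eta(y'')$. By Lemma \ref{lem:F} and \eqref{eq:cs}, replacing $F^u$ by $W^u$ costs $\prec u^{-1-1/16}$. Now use \eqref{eq:wick}, with error $\prec u^{-3/2}$. The matchings that pair two factors of the cube cancel against the term containing $\sigma_u$. This leaves
\[
-6\lambda\,(H*p_{2u})(y-y')\,(H*p_{2u})(y-y'').
\]
We restore the close triples, again with error $\prec s^{-1.01}$, and apply Lemma \ref{lem:F}(b). The result is
\[
[L_1F^s]_1=18\lambda^2\sum_yp_s(y)\,(H*p_{s+2u})(y)^2+O(s^{-1-c}).
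\]
By the local limit theorem, up to the same error, the sum is $(\gamma/4\pi D)^2\,\E[|U|^{-1}|U'|^{-1}]$. Here $U,U'$ are centered Gaussian vectors in $\R^3$, with coordinates of variance $v=4Ds$ and correlation $\rho=1/2$. This expectation equals $\frac{2\arcsin\rho}{\pi v\rho}=\frac1{6Ds}$, which proves \eqref{eq:bprime}.
\end{proof}

\subsection{The Same Estimates for the SPDE}\label{sec:gauss}
Write $\psi^N_t(x)=\sqrt N\zeta_{N^2t}(Nx)$ and $\theta'=\vartheta_N-B\log N$. On $\R^3/N\Z^3$, equation \eqref{eq:spde} becomes
\[
\partial_t\zeta=D\Delta\zeta+\eps F(\zeta)+\sqrt{2\gamma}\,\varrho*\xi,\qquad F(z)=-\lambda(z^3-3C_\varrho z)+\eps\theta'z .
\]
Proposition \ref{prop:mom} and Lemmas \ref{lem:BG} and \ref{lem:b} hold for $\zeta$. We check each input of their proofs. Now $P_t=e^{tD\Delta}$, and $Q_t$ is the semigroup of the linear equation. Weights are insensitive to unit displacements, so a kernel is measured by its total variation on products of unit cubes.

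Let $H_t=2\gamma\int_0^tp_{2s}*\varrho*\varrho\,ds$ and $H=H_\infty$, and let $\nu_m$ be the Gaussian field on $\R^3$ with mean $m$ and covariance $H$. We have $H(0)=C_\varrho$, $|H_t(x)|\lesssim\br x^{-1}$ and $|H-H_t|\lesssim\br t^{-1/2}$. By Wick's formula, $Q_t\zeta_\x$ equals \eqref{eq:dom} with $H_t$ in place of $H$. This gives Lemma \ref{lem:eval} at once. It also gives Lemma \ref{lem:odd}, because replacing $H_u$ by $H$, or moving the center of $p_u$ to $0$, has relative cost $\prec(s/u)^{1/2}$. The left side of \eqref{eq:wick} is zero, and $F^t=W^t$ up to a negligible term, which replaces Lemma \ref{lem:F}.

In \eqref{eq:leibniz} only $|S|=2$ occurs. A collision deletes one field variable from each of two factors, with the rapidly decaying coefficient $2\gamma\,\varrho*\varrho(y-y')$. By Lemma \ref{lem:w}(a) its weight is bounded by that of the term in which both variables are kept, and that term was estimated in Lemma \ref{lem:step}.

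The bound \eqref{eq:X} is a Gaussian estimate. The maximum principle gives $\|\zeta_t\|_\infty\le\|\zeta_0\|_\infty+2\sup_{s\le t}\|X_s\|_\infty+C$. This starts the induction in Proposition \ref{prop:mom}, and it lets us discard events of negligible probability.

We write $b^\circ(r)$ and $b^\circ_*$ for the constants of $\zeta$. The coefficient $B$ is unchanged, since $H$ has the same asymptotics.

\section{Swapping the Spin System for the SPDE}\label{sec:swap}

From here until Section \ref{sec:stat} we use macroscopic units and drop the superscript $N$. Put
\[
h=N^{-\delta},\qquad T=N^2h,\qquad u=h^{600},\qquad r_0=u^2,\qquad n_*=h^{-4000}.
\]
A quantity is \emph{tiny} if it is $O(N^{-c}h^{-C})$ with $c,C>0$ independent of $\delta$. We take $\delta$ so small that tiny quantities are smaller than all the fixed powers of $h$ that occur below. Then we choose $\kappa\ll\delta$.

By Lemma \ref{lem:b} and continuity in $\theta'$, we can choose $\theta'$ so that
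\begin{equation}\label{eq:match}
\theta'+b^\circ(N^2r_0)=\theta_N+b(N^2r_0)=:\beta,\qquad\theta'=\theta_N+\vartheta_*+o(1),\qquad\vartheta_*:=b_*-b^\circ_* .
\end{equation}
This defines $\vartheta_N=\theta'+B\log N$, and $\vartheta_N\to\vartheta$.

\begin{proposition}\label{prop:swap}
If $\|\phi_0\|_{-1/2}\le K$, then $\phi$ can be coupled with $\xi$ so that the solution $\psi$ of \eqref{eq:spde} started from $\phi_0$ satisfies $\sup_{t\le h}\|\phi_t-\psi_t\|_{-3/5}\le h^4$ with probability at least $1-h^4$.
\end{proposition}

Let $\cP_t=e^{tD\Delta}$ and $(\cI G)_t=\int_0^t\cP_{t-s}G_s\,ds$. Let $\Pi_n$, for $n\in\{1,2,4,\dots\}$, be the Littlewood--Paley block at frequency $n$. The lattice and continuum heat kernels at microscopic time $s$ differ by $O(\br s^{-1/2})$ in $L^1$. Therefore
\begin{equation}\label{eq:norms}
1+\|\phi\|_{-1/2}\asymp\sup_{s\le N^2}\br s^{1/4}\|P_s\eta\|_\infty,
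\end{equation}
and the initial state is good for both models.

Let $\cF_t(x)=N^{3/2}F_{\lfloor Nx\rfloor}(\eta_{N^2t})$ be the rescaled drift, and let $\cF^\circ$ be that of $\psi$. The kernel of $\Pi_n\cP_s$ is $e^{-csn^2}$ times a kernel spread at macroscopic scale $1/n$. So \eqref{eq:Lp} gives, for both models,
\begin{equation}\label{eq:apriori}
\|\Pi_n\cP_s\cF_t(x)\|_{L^p}\la e^{-csn^2}(n^{3/2}+t^{-3/4}),\qquad\sup_{t\le h}\|\Pi_n(\cI\cF)_t\|_\infty\la n^{-1/2}\quad\text{w.o.p.}
\end{equation}
We will also use the elementary product estimate
\begin{equation}\label{eq:bony}
\|\Pi_n(VZ)\|_\infty\lesssim\|Z\|_\infty\sum_{n'\lesssim n}\|\Pi_{n'}V\|_\infty+\sum_{n'\asymp n''\gtrsim n}\|\Pi_{n'}V\|_\infty\|\Pi_{n''}Z\|_\infty .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:swap}]
\textbf{Step 1: coupling the noises.} Rescale $\cM$ in the same way as $\eta$. Let $\cM^k$, for $|k|\lesssim n_*$, be its coordinates in the real Fourier basis $(e_k)$. These martingales have jumps $O(N^{-5/2})$ at total rate $O(N^5)$. The density of $\br{\cM^k,\cM^l}$ is the average over $x$ of $4c_xe_ke_l$, with $e_k,e_l$ averaged over lattice cells.

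After microscopic time $s=\sqrt N$, this density differs from $2\gamma1_{k=l}$ by a tiny amount in $L^2$. To see this, put $G_x=4c^0_x-2\gamma$. Since $\sum_y\mu(y)H(y)=1-\gamma$, the polynomial $Q_{s/2}G_x$ is a constant $O(s^{-1/2})$ plus a spread quadratic part. By Lemma \ref{lem:eval}, $|Q_sG_x|\la s^{-1/2}$ on good states. If $|x-x'|>s$, then $Q_s(G_xG_{x'})$ factorizes up to a negligible error. By Dynkin's formula, the perturbation changes this expectation by $O(\eps s)$. Hence $|\E\,G_xG_{x'}|\la N^{-1/2}$ for such pairs, which proves the claim.

Let $\mathsf W^k$ be independent Brownian motions of variance $2\gamma$. Let $\Theta$ be a smooth function of all the coordinates on a time grid of mesh $N^{-c_1}$. We use Lindeberg's method in continuous time: apply It\^o's formula, along $\cM$, to the expectation of $\Theta$ when the future increments are those of $\mathsf W$. This gives
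\[
|\E\Theta(\cM)-\E\Theta(\mathsf W)|\la(n_*N^{c_1})^C\|\Theta\|_{C^3}N^{-1/4}.
\]
Take $c_1$ small, and let $\Theta$ be the indicator of the $N^{-c_1}$-neighborhood of an arbitrary closed set, mollified at that scale. Strassen's theorem provides a coupling in which $\cM^k-\mathsf W^k$ is tiny on the grid, outside an event of tiny probability. Between grid points both processes move by $\prec N^{-c_1/2}$ w.o.p.

Complete $\mathsf W$ to the noise $\sqrt{2\gamma}\,\xi$, and put $\sX=\cI(\sqrt{2\gamma}\,\varrho_N*\xi)$. Then $\psi_t=\cP_t\phi_0+\sX_t+(\cI\cF^\circ)_t$. At frequencies $\lesssim n_*$, the symbol of $N^2\cA$ differs from that of $D\Delta$ by a tiny amount. After an integration by parts in time, we find that
\begin{equation}\label{eq:low}
\Pi_n\big(\phi_t-\cP_t\phi_0-\sX_t-(\cI\cF)_t\big)\text{ is tiny, uniformly in }n\le n_*\text{ and }t\le h.
\end{equation}
We work on this event. Every other probabilistic bound below concerns just one of the two models, so it holds w.o.p.\ under the coupling. Put
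\[
Z=\cI(\cF-\cF^\circ),\qquad U=\sup_{t\le h}\|Z_t\|_\infty,\qquad\Sigma_r(t)=\sum_nne^{-crn^2}\|\Pi_nZ_t\|_\infty .
\]
Our goal is $U\la h^5$. So far we know from \eqref{eq:apriori} that $\|\Pi_nZ\|_\infty\la n^{-1/2}$, and hence $\Sigma_r\la r^{-1/4}$.

\textbf{Step 2: a Lipschitz bound.} For $1/n_*\le r\le h$ set
\[
\cN_r(\phi)=-\lambda\big((\cP_r\phi)^3-3\sigma(r)\cP_r\phi\big),\qquad\sigma(r)=2\gamma\int_r^\infty(8\pi Ds)^{-3/2}ds .
\]
By the local limit theorem, $N^{3/2}W^{N^2r}$ differs from $\cN_r(\phi)+\theta_N\cP_r\phi$ by a tiny amount. The rescaled error in \eqref{eq:BG0} is tiny too. The same holds for $\psi$, with $\theta'$ in place of $\theta_N$.

By \eqref{eq:low}, up to a tiny error,
\[
\cN_r(\phi_t)-\cN_r(\psi_t)=V_t\,\cP_rZ_t,\qquad V=-\lambda\big(a_1^2+a_1a_2+a_2^2-3\sigma(r)\big).
\]
Here $a_i=\cP_r\sX+y_i$, where $y_1=\cP_r(\cP_t\phi_0+\cI\cF)$ and $y_2=\cP_r(\cP_t\phi_0+\cI\cF^\circ)$. We have $\|y_i\|_\infty\la t^{-1/4}$ and $\|y_i\|_{1/2}\la t^{-1/2}$. Standard Gaussian chaos estimates give, w.o.p.,
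\[
\|\Pi_n\sX_t\|_\infty\prec n^{1/2},\qquad\big\|\Pi_n\big((\cP_r\sX_t)^2-\E(\cP_r\sX_t)^2\big)\big\|_\infty\prec n,
\]
and $|\E(\cP_r\sX_t)^2-\sigma(r)|\lesssim t^{-1/2}$. The field $\sX$ has only $O(\log N)$ nonzero blocks, so \eqref{eq:bony} yields
\begin{equation}\label{eq:V}
\|\Pi_nV_t\|_\infty\la n+t^{-1/2}.
\end{equation}
A second use of \eqref{eq:bony} gives, for $n\le n_*$,
\begin{equation}\label{eq:lip}
\|\Pi_n(\cN_r(\phi_t)-\cN_r(\psi_t))\|_\infty\la(n+t^{-1/2})U+\Sigma_r(t)+\text{tiny}.
\end{equation}

\textbf{Step 3: the difference has regularity one.} We claim that
\begin{equation}\label{eq:high}
\|\Pi_nZ_t\|_\infty\la n^{-1}U+n^{-7/6}t^{-1/2}\qquad(n\le1/r_0,\ t\le h).
\end{equation}
By \eqref{eq:apriori}, the times $s\le n^{-2}$ in the integral defining $\Pi_nZ_t$ contribute $\la n^{-1/2}e^{-ctn^2}\lesssim n^{-3/2}t^{-1/2}$. This settles the case $n\le h^{-1/2}$.

For larger $n$ take $r=n^{-10/3}\ge1/n_*$. For $s\ge n^{-2}$ we replace $\cF_s$ by $\cN_r(\phi_{s-r})$. The error consists of a tiny term, the term $\theta_N\cP_r\phi_{s-r}$, and the rescaling of $Y^{N^2r}$. Split the last of these into its conditional mean given the past at time $s-2r$ and a centered part. By \eqref{eq:BG1}, the conditional mean is $\la r^{-1/4}$, and so is $\theta_N\cP_r\phi$. Together they contribute $\la n^{-2}r^{-1/4}=n^{-7/6}$.

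For the centered part, cut time into intervals of length $2r$. The integrals over alternate intervals are martingale differences. By \eqref{eq:Lp}, an interval near time $s$ contributes $\la rn^{3/2}e^{-c(t-s)n^2}$ in $L^p$. Burkholder's inequality bounds the sum by $\la(rn)^{1/2}=n^{-7/6}$.

Make the same replacement for $\psi$ and subtract. Then \eqref{eq:high} follows from \eqref{eq:lip} and $\Sigma_r\la r^{-1/4}$.

\textbf{Step 4: low frequencies.} Now we use the finer replacement, with error
\[
\mathcal E_s=\cF_s-1_{s\ge3u}\big(\cN_{r_0}(\phi_{s-r_0})+\beta\cP_{r_0}\phi_{s-r_0}\big).
\]
Each Fourier coefficient of $\cI\mathcal E$ is $\la u^{1/4}$ w.o.p. Indeed, a Fourier mode is a kernel spread over the whole torus. By \eqref{eq:Lp}, the Fourier coefficients of $\mathcal E_s$ are thus $\la s^{-3/4}$ in $L^p$. So the times $s\le3u$ contribute $\la u^{1/4}$. For later times, \eqref{eq:BG2} bounds the conditional mean given the past at $s-3u$ by $\la u^{1/4}+r_0^{1/2}u^{-3/4}=2u^{1/4}$, up to a tiny term. Burkholder's inequality bounds the centered part by $\la(u\int_{3u}^\infty s^{-3/2}ds)^{1/2}\lesssim u^{1/4}$.

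By \eqref{eq:match}, the same holds for $\psi$ with the same $\beta$, and $|\beta|\prec1$. Define
\[
U'=\sup_{t\le h}\ \sup_{n\le1/r_0}t^{1/2}n\|\Pi_nZ_t\|_\infty,
\]
so that $\Sigma_{r_0}(t)\prec t^{-1/2}U'$. Subtract the two replacements, and use \eqref{eq:lip} together with
\[
\int_0^te^{-c(t-s)n^2}(n+s^{-1/2})\,ds\lesssim n^{-1}\wedge t^{1/2}.
\]
We obtain
\begin{equation}\label{eq:lowfreq}
\|\Pi_nZ_t\|_\infty\la(n^{-1}\wedge t^{1/2})(U+U')+n^3u^{1/4}\qquad(n\le1/r_0).
\end{equation}

\textbf{Step 5: conclusion.} Use \eqref{eq:lowfreq} for $n\le u^{-1/20}$. For larger $n$, use \eqref{eq:high} to bound $U'$, and \eqref{eq:apriori} to bound $U$. This gives
\[
U+U'\la h^{1/2}(U+U')+u^{1/120}.
\]
As $\kappa\ll\delta$, the first term can be absorbed, so $U\la h^5$. By \eqref{eq:low}, this controls $\phi-\psi$ at frequencies up to $n_*$. Both fields are $\la1$ in $\|\cdot\|_{-1/2}$ by \eqref{eq:mild}. The higher frequencies therefore contribute $\la n_*^{-1/10}$ to $\|\phi-\psi\|_{-3/5}$.
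\end{proof}

\section{Proof of Theorems \ref{thm:dyn} and \ref{thm:coup}}\label{sec:glue}

Each use of Proposition \ref{prop:swap} leaves an error $h^4$. The next lemma removes that error during the following interval.

\begin{lemma}\label{lem:control}
Let $y$ solve \eqref{eq:spde} from a rescaled spin configuration with $\|y_0\|_{-1/2}\le K$. Let $\psi$ solve \eqref{eq:spde} with the same noise and the additional drift $h^{-2}\varrho_N*(y-\psi)$, from a bounded function with $\|y_0-\psi_0\|_{-3/5}\le2h^4$. Then w.o.p., for $t\le h$, the difference $z=y-\psi$ satisfies
\[
\|z_t\|_{-3/5}\lesssim h^4,\qquad\|z_t\|_\infty\lesssim h^4t^{-3/10}e^{-t/h^2}.
\]
\end{lemma}
\begin{proof}
We have
\[
\partial_tz=(D\Delta-h^{-2})z+Vz+h^{-2}(z-\varrho_N*z),\qquad V=-3\lambda(y^2-C_\varrho N)+\theta'+3\lambda yz-\lambda z^2.
\]
We know that $\|y_t\|_\infty\la\sqrt N$ and $\|y_t\|_{-1/2}\la1$. The proof of \eqref{eq:V}, with $r=0$ and $C_\varrho N$ in place of $\sigma(r)$, gives $\|\Pi_n(y_t^2-C_\varrho N)\|_\infty\la(n\wedge N)+t^{-1/2}$. For $\tau\le h$ let
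\[
\|z\|_*=\sup_{t\le\tau}e^{t/h^2}t^{3/10}\big(\|z_t\|_\infty+t^{1/2}\sup_nn\|\Pi_nz_t\|_\infty\big).
\]
This is continuous in $\tau$ and tends to $0$ as $\tau\to0$. While it is at most $1$, \eqref{eq:bony} gives
\[
\|\Pi_nV_t\|_\infty\la t^{-1/10}\big((n\wedge N)+t^{-1/2}\big),
\]
and the same bound with $n=N$ holds for $\|V_t\|_\infty$. Apply \eqref{eq:bony} again, absorbing a factor $\log(1/t)$ into the power of $t$:
\[
\|\Pi_n(V_tz_t)\|_\infty\la e^{-t/h^2}t^{-9/20}(n+t^{-1/2})\|z\|_* .
\]
The term $h^{-2}(z-\varrho_N*z)$ obeys the same bound, because it has only frequencies $n\gtrsim N\ge h^{-2}$. So the $n$th block of the Duhamel integral is $\la e^{-t/h^2}t^{-9/20}(n^{-1}\wedge t^{1/2})\|z\|_*$. It follows that
\[
\|z\|_*\le C\|z_0\|_{-3/5}+K^Ch^{1/3}\|z\|_* .
\]
By continuity, $\|z\|_*\lesssim h^4$ up to $\tau=h$. The bound on the Duhamel integral then gives the estimate in $\|\cdot\|_{-3/5}$.
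\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coup}]
Take $c\ll\kappa$. We construct $\phi$, a white noise $\xi$ and a process $\psi$ with $\psi_0=\phi_0$, on successive intervals of length $h$. There are at most $h^{-2}$ intervals. Suppose that
\begin{equation}\label{eq:induct}
\|\phi_{jh}\|_{-1/2}\le K,\qquad\|\phi_{jh}-\psi_{jh}\|_{-3/5}\le2h^4 .
\end{equation}
On the next interval sample fresh noise $\xi$, solve \eqref{eq:spde} from $\phi_{jh}$ to get $y$, and continue $\psi$ as in Lemma \ref{lem:control}. At the end of the interval, sample the path of the spin system from its conditional law given $\xi$ under the coupling of Proposition \ref{prop:swap}. If \eqref{eq:induct} or a bound of Lemma \ref{lem:control} ever fails, we switch off the additional drift for good, and sample the spin system independently on later intervals. In all cases $\phi$ has the correct law.

The process $\psi$ solves \eqref{eq:spde} driven by $\xi+(2\gamma)^{-1/2}h^{-2}z$, where $z$ is set to $0$ after a failure. The shift is adapted. Its squared space-time $L^2$ norm is $O(h^4)$ on each interval, and $O(h^2)$ in total. By Girsanov's theorem and Pinsker's inequality, the law of the shifted noise is within $O(h)$ of white noise in total variation. Hence $\psi$ agrees with a true solution of \eqref{eq:spde} with probability $1-O(h)$.

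With probability $1-O(h)$, that true solution satisfies
\begin{equation}\label{eq:psibound}
\sup_{t\le N^c+1}\|\psi_t\|_{-1/2-\kappa/2}\le N^{\kappa/2}.
\end{equation}
For $t\ge N^{-\kappa/2}$ this follows from (S2) and a union bound. For smaller $t$ it follows from \eqref{eq:mild} and Proposition \ref{prop:mom}(a) for $\zeta$, applied with $(\kappa/2,c)$ in place of $(\delta,\kappa)$.

Outside a further event of probability $O(h^2)$, the conclusions of Proposition \ref{prop:swap}, Lemma \ref{lem:control}, Proposition \ref{prop:mom}(a) and \eqref{eq:X} hold on every interval that starts with \eqref{eq:induct}. On such an interval $\|\phi-\psi\|_{-3/5}\lesssim h^4$, and the second part of \eqref{eq:induct} holds at its end. We check the first part using \eqref{eq:norms}. For $s\le N^2h^2$, the decomposition \eqref{eq:mild} over this interval gives
\[
\br s^{1/4}\|P_s\eta\|_\infty\prec1+K^Ch^{1/4}.
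\]
For $s\ge N^2h^2$, comparison with $\psi$ and \eqref{eq:psibound} give
\[
\br s^{1/4}\|P_s\eta\|_\infty\lesssim1+N^{\kappa/2}h^{-\kappa/2}.
\]
Both bounds are $o(K)$. So \eqref{eq:induct} propagates, and the theorem follows.
\end{proof}

Theorem \ref{thm:dyn} follows by conditioning on the initial state, and combining Theorem \ref{thm:coup} with (S1) and Skorokhod's representation theorem.

\section{Applying Theorem \ref{thm:dyn} to the Stationary Laws}\label{sec:stat}

It remains to show that stationary states satisfy the hypothesis of Theorem \ref{thm:coup}. We return to microscopic time.

\begin{lemma}\label{lem:down}
Suppose $\nu_m(f)<0$ for $0<m\le1$, and let $0<a<1/4$. There is a deterministic time $t_N\le N^2$ such that, from any initial state, w.o.p.\ $\sup_{s\le N^2}\br s^{1/4}\|P_s\eta_{t_N}\|_\infty\lesssim N^a$.
\end{lemma}
\begin{proof}
Write $\bar f(m)=\nu_m(f)$. Since $\lambda>0$, we have $m\bar f(m)\le-cm^4$ on $[-1,1]$. Let $\omega=\eta-X$, so that $\partial_t\omega=\cA\omega+\eps F(\eta)$. We prove the following for a large constant $C_1$ and all $m\in[N^{a-1/2},1]$:
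\[
\text{if $\|\omega\|_\infty\le m$ at a given time, then w.o.p.\ $\|\omega\|_\infty\le m/2$ a time $\tau=C_1/(\eps m^2)$ later.}
\]
Starting from $m=1$, we use this $O(\log N)$ times, over a total time $O(N^{2-2a})$. The lemma then follows from \eqref{eq:X}.

Call the given time $0$, and take $\kappa\ll a$. Put $r=\sqrt N$ if $m\ge N^{-1/30}$, and $r=K^4m^{-4}$ otherwise. In both cases $r=o(\tau)$. Let $A_s$ be the event that $\|\omega_s\|_\infty\le2m$ and $\|P_vX_s\|_\infty\le K^{1/2}\br v^{-1/4}$ for all $v\le N^2$. We claim that, on $A_{s-2r}$,
\begin{gather}
\|\omega_{s'}-P_{s'-s+2r}\,\omega_{s-2r}\|_\infty=o(m)\quad\text{w.o.p., for }s-2r\le s'\le s,\label{eq:d1}\\
\E[F(\eta_s)\mid\cG_{s-2r}]=\bar f(P_{2r}\omega_{s-2r})+o(m^3).\label{eq:d2}
\end{gather}
We also claim that, w.o.p., for $2r\le t\le\tau$,
\begin{equation}\label{eq:d3}
\eps\int_{2r}^tP_{t-s}\big(F(\eta_s)-\E[F(\eta_s)\mid\cG_{s-2r}]\big)1_{A_{s-2r}}\,ds=o(m).
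\end{equation}

Suppose first that $m\ge N^{-1/30}$. The left side of \eqref{eq:d1} is $O(\eps r)$. The conditional mean in \eqref{eq:d2} is $F^{2r}(\eta_{s-2r})+O(\eps r)$. So Lemma \ref{lem:F}(b) proves \eqref{eq:d2}, with error $\la N^{-1/8}$. Burkholder's inequality, used as in Section \ref{sec:swap}, bounds \eqref{eq:d3} by $\prec\eps(r\tau)^{1/2}\lesssim N^{-1/4}/m=o(m)$.

Now suppose that $m<N^{-1/30}$. On $A_{s-2r}$ the state $\eta_{s-2r}$ is good for $T=2r\le N^{2-2a}$, so Sections \ref{sec:mom} and \ref{sec:mass} apply with $\delta=2a$. Proposition \ref{prop:mom}(a) bounds \eqref{eq:d1} by $\la\eps/m\le N^{-2a}m$. By \eqref{eq:BG0} and \eqref{eq:BG1}, we may replace $F(\eta_s)$ in \eqref{eq:d2} by $W^r(\eta_{s-r})$, with error $\la\eps m+m^{13/4}$, which is $o(m^3)$. Since $r^{-1/4}=m/K$, we have $P_r\eta_{s-r}=P_{2r}\omega_{s-2r}+o(m)$ w.o.p., and $\sigma_r+\eps|\theta_N|=o(m^2)$. As $\bar f(x)=-\lambda x^3+O(x^5)$, this proves \eqref{eq:d2}. In \eqref{eq:d3} we use \eqref{eq:Lp}. The times $s\ge t-r$ contribute $\la\eps r^{1/4}$. By Burkholder's inequality, the others contribute $\la\eps(r\tau)^{1/2}r^{-3/4}\lesssim\eps^{1/2}$. Both are $o(m)$.

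Combining the three claims, w.o.p.\ and until $\|\omega\|_\infty$ first reaches $2m$,
\[
\omega_t=P_t\omega_0+\eps\int_0^tP_{t-s}\bar f(\omega_s)\,ds+o(m)\qquad(t\le\tau).
\]
Let $\bar\omega$ solve this equation without the error term. On $[-2m,2m]$ the function $\bar f$ has Lipschitz constant $O(m^2)$, so Gr\"onwall's inequality gives $\|\omega_t-\bar\omega_t\|_\infty=o(m)$. By the maximum principle, $\|\bar\omega_t\|_\infty\le(m^{-2}+2c\eps t)^{-1/2}$. Hence $\|\omega\|_\infty$ does not reach $2m$, and $\|\omega_\tau\|_\infty\le m/2$ if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stat}]
Let $c$ be as in Theorem \ref{thm:coup}. By stationarity, Lemma \ref{lem:down} and \eqref{eq:norms}, we have $\|\phi^N_0\|_{-1/2}\le N^c$ w.o.p. Theorem \ref{thm:coup} then couples $\phi^N_1$ with $\psi^N_1$ so that their distance in $\cC^{-3/5}$ tends to $0$ in probability. By (S2), $\psi^N_1$ is bounded in probability in $\cC^{-11/20}$, which embeds compactly in $\cC^{-3/5}$. Since $\phi^N_0$ and $\phi^N_1$ have the same law, these laws are relatively compact on $\cC^{-3/5}$.

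Along any convergent subsequence, Theorem \ref{thm:dyn} shows that the stationary processes $\phi^N$ converge to the dynamical $\Phi^4_3$ model started from the limit law. That law is therefore invariant. By (S3) it is the $\Phi^4_3$ measure.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACDM} O. Al Hammal, H. Chat\'e, I. Dornic, M. A. Mu\~noz, \emph{Langevin description of critical phenomena with two symmetric absorbing states}, Phys. Rev. Lett. 94 (2005), 230601.
\bibitem{BPRS} L. Bertini, E. Presutti, B. R\"udiger, E. Saada, \emph{Dynamical fluctuations at the critical point: convergence to a nonlinear stochastic PDE}, Theory Probab. Appl. 38 (1993).
\bibitem{BG} M. Bramson, D. Griffeath, \emph{Renormalizing the 3-dimensional voter model}, Ann. Probab. 7 (1979).
\bibitem{CLT} L. Cardoso, C. Landim, K. Tsunoda, \emph{Critical stationary fluctuations in reaction--diffusion processes}, arXiv:2603.09039.
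\bibitem{CC} R. Catellier, K. Chouk, \emph{Paracontrolled distributions and the 3-dimensional stochastic quantization equation}, Ann. Probab. 46 (2018).
\bibitem{CDP} J. T. Cox, R. Durrett, E. Perkins, \emph{Voter model perturbations and reaction diffusion equations}, Ast\'erisque 349 (2013).
\bibitem{DL} B. Dagallier, C. Landim, \emph{Critical dynamical fluctuations in reaction-diffusion processes}, arXiv:2505.20008.
\bibitem{DP} A. De Masi, E. Presutti, \emph{Mathematical Methods for Hydrodynamic Limits}, Lecture Notes in Math. 1501, Springer, 1991.
\bibitem{Dr} R. Drogin, \emph{Long range voter models and dynamical fractional Brownian motion}, arXiv:2311.03662.
\bibitem{DG} J.-M. Drouffe, C. Godr\`eche, \emph{Coarsening and persistence in a class of stochastic processes interpolating between the Ising and voter models}, arXiv:cond-mat/9807356.
\bibitem{FR} J. Fritz, B. R\"udiger, \emph{Time dependent critical fluctuations of a one dimensional local mean field model}, Probab. Theory Related Fields 103 (1995).
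\bibitem{FG} M. Furlan, M. Gubinelli, \emph{Weak universality for a class of 3d stochastic reaction-diffusion models}, arXiv:1708.03118.
\bibitem{GJ} P. Gon\c calves, M. Jara, \emph{Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{GMW} P. Grazieschi, K. Matetski, H. Weber, \emph{The dynamical Ising--Kac model in 3D converges to $\Phi^4_3$}, arXiv:2303.10242.
\bibitem{GJH} G. Grinstein, C. Jayaprakash, Y. He, \emph{Statistical mechanics of probabilistic cellular automata}, Phys. Rev. Lett. 55 (1985).
\bibitem{Ha02} M. Hairer, \emph{Exponential mixing properties of stochastic PDEs through asymptotic coupling}, Probab. Theory Related Fields 124 (2002).
\bibitem{Ha14} M. Hairer, \emph{A theory of regularity structures}, Invent. Math. 198 (2014).
\bibitem{HI} M. Hairer, M. Iberti, \emph{Tightness of the Ising--Kac model on the two-dimensional torus}, J. Stat. Phys. 171 (2018).
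\bibitem{HMk} M. Hairer, K. Matetski, \emph{Discretisations of rough stochastic PDEs}, Ann. Probab. 46 (2018).
\bibitem{HMy} M. Hairer, J. Mattingly, \emph{The strong Feller property for singular stochastic PDEs}, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).
\bibitem{HSc} M. Hairer, P. Sch\"onbauer, \emph{The support of singular stochastic PDEs}, Forum Math. Pi 10 (2022).
\bibitem{HX} M. Hairer, W. Xu, \emph{Large scale behaviour of 3D continuous phase coexistence models}, arXiv:1601.05138.
\bibitem{HS} A. Hammond, S. Sheffield, \emph{Power law P\'olya's urn and fractional Brownian motion}, Probab. Theory Related Fields 157 (2013).
\bibitem{HL} R. Holley, T. Liggett, \emph{Ergodic theorems for weakly interacting infinite systems and the voter model}, Ann. Probab. 3 (1975).
\bibitem{MoW} A. Moinat, H. Weber, \emph{Space-time localisation for the dynamic $\Phi^4_3$ model}, Comm. Pure Appl. Math. 73 (2020).
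\bibitem{MW1} J.-C. Mourrat, H. Weber, \emph{Convergence of the two-dimensional dynamic Ising--Kac model to $\Phi^4_2$}, Comm. Pure Appl. Math. 70 (2017).
\bibitem{MW2} J.-C. Mourrat, H. Weber, \emph{The dynamic $\Phi^4_3$ model comes down from infinity}, Comm. Math. Phys. 356 (2017).
\bibitem{PS} E. Presutti, H. Spohn, \emph{Hydrodynamics of the voter model}, Ann. Probab. 11 (1983).
\bibitem{SX} H. Shen, W. Xu, \emph{Weak universality of dynamical $\Phi^4_3$: non-Gaussian noise}, arXiv:1601.05724.
\bibitem{Z} I. Z\"ahle, \emph{Renormalization of the voter model in equilibrium}, Ann. Probab. 29 (2001).
\end{thebibliography}
\end{document}
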